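\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\ep{\varepsilon}
\def\pr{\mathrm{pr}}
\def\wh{\widehat}

\begin{document}

\title{Lagrangian embeddings of stabilized manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a closed, connected, orientable manifold of dimension $n\ge 4$ which has $S^k\times S^{n-k}$ as a connected summand, where $k$ is even and $2\le k\le n-2$. We prove that $L$ admits a Lagrangian embedding into $\C^n$ if and only if it admits a totally real embedding and $b_1(L)>0$. Thus, after one stabilization which does not change the fundamental group, Gromov's theorem is the only symplectic obstruction. For example, a closed oriented four-manifold with an $S^2\times S^2$ summand is Lagrangian in $\C^4$ exactly when its Euler characteristic and signature vanish. The proof combines an explicit local model, built on a family of Harvey-Lawson type cones, with the Lagrangian caps of Eliashberg-Murphy.
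\end{abstract}

\maketitle

\section{Introduction}

Which closed $n$-manifolds $L$ admit Lagrangian embeddings into $\C^n$? There is an obstruction of classical topology: $L$ must admit a totally real embedding. Gromov \cite{Gromov} found the first symplectic obstruction, $b_1(L)>0$. A much stronger one was proposed by Fukaya \cite{Fukaya} and established by Irie \cite{Irie}: if $L$ is aspherical and spin, then some nontrivial element of $\pi_1(L)$ has a centralizer of finite index. This settles the question for prime orientable three-manifolds. In higher dimensions a wide gap remains between the known obstructions and the known constructions.

In this paper we answer the question for orientable manifolds in every dimension $n\ge4$, \textit{after one stabilization}, that is, for manifolds
\[
L=M\#(S^k\times S^{n-k}),\qquad k\text{ even},\quad 2\le k\le n-2.
\]
For these, the topological obstruction and Gromov's obstruction are the only ones (Theorem \ref{main}). The stabilization changes neither $\pi_1$ nor $b_1$, so the loops which carry symplectic area have to be found in the arbitrary manifold $M$.

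The result is suggested by Fukaya's argument. There, the boundaries of holomorphic disks deform the chains on the loop space of $L$, and since $L$ is displaceable the deformation has to kill the unit. For aspherical $L$ this forces a large centralizer. Suppose instead that $L$ contains a $k$-sphere $S$, and that the boundaries of a family of disks sweep out a cycle $\Sigma$ meeting $S$ once. One then expects the deformed differential on the based loop space to send $S$ to the class of a single loop. That class is invertible, so the unit is killed whatever $\pi_1(L)$ is. This reasoning is only motivation, and our construction does not use it.

We realize this picture by a local model $N$, which is a plumbing of $\Sigma=S^1\times S^{n-k-1}$ and $S=S^k$. A single formula gives Lagrangian embeddings $j_\ep$ of $N$ in which the circle factor of $\Sigma$ has area $\pi\ep$. At $\ep=0$ these circles collapse, and the model becomes exact and singular. The main point is that its Legendrian boundary is then \textit{loose}. By the theorem of Eliashberg-Murphy \cite{EM} we can attach the rest of $L$ as an embedded cap. Finally we make $\ep$ positive again. This changes the model near its boundary by a small closed one-form, and $b_1(L)>0$ allows us to place $N$ in $L$ so that the one-form extends over the cap.

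Here are some consequences.
\begin{itemize}
\item[(i):] A closed oriented four-manifold with an $S^2\times S^2$ summand is Lagrangian in $\C^4$ if and only if its Euler characteristic and signature vanish (Corollary \ref{even}).
\item[(ii):] For $n\ge5$, every closed orientable $n$-manifold with $b_1>0$ which admits a Lagrangian immersion admits a Lagrangian embedding after connected sums with products of spheres of about the middle dimension (Corollary \ref{stable}).
\item[(iii):] Gromov's theorem is the only restriction on the homotopy type of a Lagrangian submanifold of $\C^n$ in degrees below $\lfloor (n-1)/2\rfloor$ (Corollary \ref{type}).
\end{itemize}
Earlier work is discussed in Section 3.

The paper is organized as follows. Section 2 collects the $h$-principles which we use. Section 3 states the main result and derives its corollaries. Section 4 constructs the local model. Section 5 proves the main result assuming two propositions, one on looseness and one on formal data, and these are proved in Sections 6 and 7.

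\textbf{Conventions.} Manifolds are smooth. On a cotangent bundle we use the Liouville form $-\xi\cdot dq$, and $T^*\R^n$ is identified with $\C^n$ by $q+i\xi$. The \textit{area class} of a Lagrangian immersion into $\C^n$ is the class of the pullback of a primitive of the symplectic form. The immersion is \textit{exact} if this class vanishes.

\section{Preliminaries on Lagrangian immersions and caps}

\subsection{Lagrangian frames}

A \textit{Lagrangian frame} on an $n$-manifold $V$ is a fiberwise injective linear map $\Phi:TV\to\C^n$ with Lagrangian images. It has a Maslov class $\mu(\Phi)\in H^1(V;\Z)$, defined by $\det^2$. A map $g:V\to U(n)$ gives a new frame $g\Phi$, and any two frames are related in this way up to homotopy. We use the $h$-principle of Gromov and Lees in its relative form; see \cite{Lees} and Chapter 16 of \cite{EMi}.

\begin{thm}\label{GL}
Let $V$ be compact, and let $\Phi$ be a Lagrangian frame which near $\partial V$ is the differential of an exact Lagrangian immersion $f_\partial$. Then there is an exact Lagrangian immersion $f:V\to\C^n$, equal to $f_\partial$ near $\partial V$, such that $df$ is homotopic to $\Phi$ relative to a neighborhood of $\partial V$.
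\end{thm}

\subsection{Self-intersection index}

Let $f$ be an immersion of an oriented $n$-manifold into $\C^n$ with finitely many double points, all transverse. Its \textit{self-intersection index} $I(f)$ is the signed number of double points if $n$ is even, and their number modulo $2$ if $n$ is odd \cite{Whitney}.

If the source $L$ is closed, the Smale-Hirsch theorem shows that $I(f)$ depends only on the homotopy class of the real monomorphism $df$. Thus $I(\Phi)$ is defined for every Lagrangian frame $\Phi$ on $L$. The normal bundle of a Lagrangian immersion is isomorphic to $TL$, so Whitney's formula gives
\begin{equation}\label{whitney}
2I(\Phi)=\pm\chi(L)\qquad(n\text{ even}).
\end{equation}

\begin{lem}\label{index}
Let $L$ be closed and oriented. If $g:L\to U(n)$ factors through a sphere $S^d$ with $1\le d<n$, then $I(g\Phi)=I(\Phi)$.
\end{lem}
\begin{proof}
By (\ref{whitney}) we may assume that $n$ is odd. Join immersions representing $\Phi$ and $g\Phi$ by a generic homotopy $(f_s)$ of smooth maps. The double points of the maps $f_s$ form a one-manifold. Its ends are the double points of $f_0$ and $f_1$, and the points at which some $df_s$ is not injective. Hence $I(g\Phi)-I(\Phi)$ is the number, modulo $2$, of degenerate points of a generic homotopy of bundle maps from $\Phi$ to $g\Phi$.

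Such a homotopy is a bundle map $TL\to E$ over $L\times S^1$, where $E$ is the complex vector bundle with clutching function $g$. By the Thom-Porteous formula the number is $w_{n+1}(E-TL)[L\times S^1]$. Now $E$ is pulled back from $S^d\times S^1$, is orientable, and is trivial on $S^d\times\{\mathrm{pt}\}$. So $w(E)-1$ is a multiple of the pullback of the top class of $S^d\times S^1$. The number is therefore a multiple of $w_{n-d}(-TL)[F]$, where $F$ is a regular fiber of $L\to S^d$. Since $F$ has trivial normal bundle, this equals $w_{n-d}(-TF)[F]$, which vanishes because $F$ embeds in $\R^{2(n-d)}$.
\end{proof}

\subsection{Loose Legendrian submanifolds and caps}

Let $Y$ be a contact manifold of dimension $2n-1\ge5$. Following Murphy \cite{Murphy} (see also Section 7.7 of \cite{CE}), a connected Legendrian submanifold of $Y$ is \textit{loose} if it has a loose chart. Such a chart is the product of a box in $\R^3$ containing a standard zigzag with a sufficiently large ball in $T^*\R^{n-2}$. The Legendrian submanifold must meet it in the product of the zigzag and the zero section. Looseness is preserved by Legendrian isotopy. We use the following well-known criterion.

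\begin{lem}\label{fish}
Let $\Lambda\subset Y$ be a connected Legendrian submanifold. Suppose that an open subset of $Y$ is contactomorphic to
\[
(\R^3\times T^*Q,\ dc-b\,da-\xi\cdot dq),\qquad Q\ne\emptyset,
\]
and meets $\Lambda$ in $\ell\times Q$, where $\ell\subset\R^3$ is a properly embedded Legendrian line. If the front of $\ell$ consists of one cusp and two branches which meet again exactly once, transversely, then $\Lambda$ is loose.
\end{lem}
\begin{proof}
Perform a first Legendrian Reidemeister move on one branch, between the cusp and the crossing, with the new cusps outside the loop. The two strands leaving the old cusp now cross a common third strand. A second Reidemeister move removes both crossings, and the resulting front contains a zigzag. Thus some contactomorphism $\varphi$ of $\R^3$ takes $\ell$ to a curve which meets a box in a standard zigzag.

If $\varphi$ multiplies $dc-b\,da$ by a function $e^\nu$, then $\varphi$ together with $\xi\mapsto e^\nu\xi$ is a contactomorphism of $\R^3\times T^*Q$. So we may assume that $\ell$ itself contains the zigzag. Finally, $T^*Q$ contains all of $T^*\R^{n-2}$, as the cotangent bundle of a coordinate chart. Hence the size condition is satisfied.
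\end{proof}

A Liouville manifold $X$ has a \textit{negative end} if it contains the negative half $(-\infty,0]\times Y$ of a symplectization as a closed subset. A proper Lagrangian immersion is \textit{cylindrical at $-\infty$} if, far down this end, it is a cylinder over a Legendrian submanifold of $Y$.

\begin{thm}[Eliashberg-Murphy, Theorem 2.3 in \cite{EM}]\label{caps}
Let $X$ be a simply connected Liouville manifold of dimension $2n\ge8$ with a negative end. Let $f$ be a proper, exact, self-transverse Lagrangian immersion of a connected manifold into $X$, with finitely many double points, which is cylindrical at $-\infty$ over a connected loose Legendrian submanifold. If $I(f)=0$, then a compactly supported Hamiltonian regular homotopy connects $f$ to an embedding.
\end{thm}

The resulting embedding is again exact and Lagrangian.

\section{Main result}

\begin{thm}\label{main}
Let $n\ge4$, and let $k$ be an even integer with $2\le k\le n-2$. Let $M$ be a closed, connected, orientable $n$-manifold and $L:=M\#(S^k\times S^{n-k})$. The following conditions are equivalent:
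\begin{enumerate}
\item[(i):] $L$ admits a Lagrangian embedding into $\C^n$.
\item[(ii):] $b_1(L)>0$ and $L$ admits a totally real embedding into $\C^n$.
\item[(iii):] $b_1(L)>0$ and $L$ has a Lagrangian frame $\Phi$ with $I(\Phi)=0$.
\end{enumerate}
When they hold, for every primitive class $\alpha\in H^1(L;\Z)$ there is a Lagrangian embedding of $L$ with area class $\alpha$ and Maslov class $(2-k)\alpha$.
\end{thm}

The implication (i)$\Rightarrow$(ii) is Gromov's theorem \cite{Gromov}. The implication (ii)$\Rightarrow$(iii) holds because $GL(n,\C)$ retracts onto $U(n)$, so that the differential of a totally real embedding is homotopic through monomorphisms to a Lagrangian frame. The new part is (iii)$\Rightarrow$(i). For the computation of $I(\Phi)$ in odd dimensions, see Audin \cite{Audin}.

\begin{rem}
The summand cannot be omitted. Let $Q$ be a closed orientable hyperbolic three-manifold with $b_1(Q)>0$. Then $Q\times Q$ is parallelizable and satisfies (iii) by (\ref{whitney}), but the theorem of Fukaya and Irie recalled in the introduction shows that it is not Lagrangian in $\C^6$. By Theorem \ref{main}, the manifold $(Q\times Q)\#(S^3\times S^3)\#(S^2\times S^4)$ is Lagrangian, even with vanishing Maslov class.

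When $n$ is odd the parity of $k$ is no restriction, since the two factors can be exchanged. We make no claim when both spheres have odd dimension.
\end{rem}

\begin{cor}\label{even}
Let $L$ be as in Theorem \ref{main}, with $n$ even. Then $L$ admits a Lagrangian embedding into $\C^n$ if and only if $TL\otimes\C$ is trivial, $\chi(L)=0$ and $b_1(L)>0$. When $n=4$, this holds if and only if the Euler characteristic and the signature of $L$ vanish.
\end{cor}
\begin{proof}
A Lagrangian frame exists exactly when $TL\otimes\C$ is trivial, so the first assertion follows from (\ref{whitney}). When $n=4$, the $SU(4)$-bundle $TL\otimes\C$ is classified by $c_2=-p_1(L)$, which is $-3$ times the signature. Moreover $\chi(L)=0$ implies $b_1(L)>0$.
\end{proof}

\begin{cor}\label{stable}
Let $n\ge5$ and $d:=\lfloor (n-1)/2\rfloor$. Let $M$ be a closed, connected, orientable $n$-manifold such that $b_1(M)>0$ and $TM\otimes\C$ is trivial.
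\begin{enumerate}
\item[(i):] If $n$ is odd, the connected sum of $M$ with either one or two copies of $S^d\times S^{d+1}$ is Lagrangian in $\C^n$.
\item[(ii):] If $n$ is even, the connected sum of $M$ with suitable numbers of copies of $S^d\times S^{d+2}$ and $S^{d+1}\times S^{d+1}$ is Lagrangian in $\C^n$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{GL}, $M$ has a Lagrangian immersion. A product of two spheres has one as well, namely a product of Whitney spheres. Given two Lagrangian immersions $f_1$ and $f_2$, move them so that they intersect transversely, and apply Lagrangian surgery \cite{Polterovich} at one intersection point. This gives a Lagrangian immersion of the connected sum. The number of intersection points is even, so its index is $I(f_1)+I(f_2)+1$ modulo $2$.

The double locus of a product of Whitney spheres consists of two transverse points and two clean spheres. Each sphere contributes its Euler characteristic modulo $2$, so the index is even. Thus for odd $n$ each added summand changes the index by one, and (i) follows.

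For even $n$, $\chi(M)$ is even by (\ref{whitney}). Adding the product of even spheres raises the Euler characteristic by $2$, and adding the product of odd spheres lowers it by $2$. So we can reach $\chi=0$ using at least one summand of the first kind, and apply Corollary \ref{even}.
\end{proof}

\begin{cor}\label{type}
Let $n$ and $d$ be as in Corollary \ref{stable}. For every finite connected simplicial complex $Z$ with $b_1(Z)>0$, there are a closed orientable Lagrangian submanifold $L\subset\C^n$ and a $d$-connected map $L\to Z$.
\end{cor}
\begin{proof}
Embed the $d$-skeleton of $Z$ in $\R^{n+1}$, and let $M$ be the boundary of a smooth regular neighborhood. Then $M$ is stably parallelizable, and $M\to Z$ is $d$-connected by general position. In particular $b_1(M)>0$. Apply Corollary \ref{stable}, and note that the map collapsing the added summands is $d$-connected.
\end{proof}

Let us compare these results with earlier work. The standard sources of Lagrangian submanifolds of $\C^n$ are products of an embedding with an immersion \cite{ALP}, and surgery on double points \cite{Polterovich}. Ekholm-Eliashberg-Murphy-Smith \cite{EEMS} used Theorem \ref{caps} to reduce the number of double points, and proved in particular that $M\#(S^1\times S^2)$ is Lagrangian in $\C^3$ for every closed orientable three-manifold $M$. That is the closest precedent for Theorem \ref{main}, and we follow its scheme of capping off a local piece with loose boundary. The same scheme was used for nonorientable three-manifolds by Yoshiyasu \cite{Yoshiyasu}. Surgery on a double point adds a free factor $\Z$ to the fundamental group, and the new loop carries the area. In our model the area class is nonzero on the boundary of the local piece, which is why the fundamental group can be left unchanged.

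For $k=2$ the singularity of our model is the Harvey-Lawson cone \cite{HL}. Dimitroglou Rizell-Golovko \cite{DG} showed that its link in $S^5$ admits an exact Lagrangian cobordism to a loose sphere, and hence a cap. Sections 4 and 6 give a higher-dimensional version of such a cobordism, for a family of cones over a sphere, with only one handle attached for the whole family.

On the side of obstructions, Li has shown that nontrivial connected sums of closed spin aspherical manifolds of even dimension are not Lagrangian in $\C^n$ \cite{Li2}, and that a closed spin Lagrangian submanifold with $\pi_2=0$ has nonzero Maslov class \cite{Li1}. Our embeddings have zero Maslov class exactly when $k=2$.

In the remaining sections we fix $n$, $k$, $L$ and $\alpha$ as in Theorem \ref{main}, assume (iii), and construct the embedding.

\section{The local model}

\subsection{The ambient space}

Let $m:=n-k-1\ge1$, and let $P$ be the unit sphere in $\R^{m+1}$, with points $p=(p_0,\ldots,p_m)$ and north pole $p_*=(1,0,\ldots,0)$. Put
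\[
W:=\C^k\times\C\times T^*P,\qquad
\lambda:=\tfrac12\,\mathrm{Im}(\bar w\cdot dw+\bar z\,dz)-\xi\cdot dp,
\]
with coordinates $(w,z,p,\xi)$. The Liouville flow is
\[
\psi^s(w,z,p,\xi)=(e^{s/2}w,\,e^{s/2}z,\,p,\,e^s\xi).
\]
Its fixed set is $P_0:=\{w=0,\,z=0,\,\xi=0\}$, and $W\setminus P_0$ is the symplectization of the closed contact manifold $Y:=(W\setminus P_0)/\R$.

\subsection{The manifold $N$ and the maps $j_\ep$}

Define $h:P\to[0,\sqrt2]$ by $h(p):=(1+p_0)/\sqrt2$. In this subsection we only use that $h$ takes values in $[0,\sqrt2]$ and has $1$ as a regular value. Choose a large number $T$ and a smooth function $\kappa:\R\to[0,1]$ such that
\[
\kappa=0\text{ on }(-\infty,1],\quad \kappa'>0\text{ on }(1,T),\quad \kappa=1\text{ on }[T,\infty),\quad t\kappa'(t)\le1.
\]
For $(\phi,t,p)\in\R\times\R\times P$ we set
\[
\sigma:=\kappa(t)h(p),\qquad G:=t(2\phi+\sigma\sin2\phi),\qquad H:=\partial_\phi G=2t(1+\sigma\cos2\phi).
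\]

\begin{lem}\label{regular}
$dH\ne0$ wherever $H=0$. If moreover $t\ge T$, then $(\partial_\phi H,d_pH)\neq0$.
\end{lem}
\begin{proof}
If $t=0$ then $\partial_tH=2$. Otherwise $\sigma\cos2\phi=-1$, so $t>1$ and $\sigma\ge1$. If $\sigma>1$ then $\partial_\phi H=-4t\sigma\sin2\phi\ne0$. If $\sigma=1$ then $dH=-2t(h\kappa'dt+\kappa\,dh)$. In this case $h\kappa'>0$ when $t<T$, while $h=1$ and $dh\ne0$ when $t\ge T$.
\end{proof}

Thus we obtain a smooth $n$-manifold
\[
N:=\{(\phi,u,t,p)\in\R\times\R^k\times\R\times P\mid |u|^2=2H\}\big/\bigl((\phi,u)\sim(\phi+\pi,-u)\bigr).
\]
The function $t$ is proper and nonnegative on $N$. We write $N_{\le r}$, $N_r$, $N_{[r,r']}$ and so on for its preimages. On $N_{\le1}$ we have $t=|u|^2/4$, and we set
\[
\Sigma:=N_0=(\R/\pi\Z)\times P.
\]
For $0\le\ep\le1$ define
\begin{equation}\label{model}
j_\ep:N\to W;\qquad (\phi,u,t,p)\mapsto\bigl(e^{-i\phi}u,\ \sqrt{2t+\ep}\;e^{i\partial_tG},\ p,\ d_pG\bigr).
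\end{equation}
This is well defined, since $\phi\mapsto\phi+\pi$ adds $2\pi t$ to $G$. It is continuous in $(\ep,x)\in[0,1]\times N$, and smooth outside $\{0\}\times\Sigma$. When $k=2$, the restriction to $N_{\le1}$ is the product of $P$ with the Harvey-Lawson cone ($\ep=0$) or its smoothing ($\ep>0$).

\begin{lem}\label{embedding}
For $\ep>0$, $j_\ep$ is a Lagrangian embedding and $[j_\ep^*\lambda]=\ep[d\phi]$. The restriction of $j_0$ to $N\setminus\Sigma$ is an exact Lagrangian embedding.
\end{lem}
\begin{proof}
We work where $2t+\ep>0$. Since $|u|^2/2=\partial_\phi G$,
\begin{align*}
j_\ep^*\lambda&=-\partial_\phi G\,d\phi+(t+\ep/2)\,d(\partial_tG)-d_pG\\
&=d(t\,\partial_tG-G)+(\ep/2)\,d(\partial_tG).
\end{align*}
Both $t\,\partial_tG-G$ and $\partial_tG-2\phi$ are functions on $N$. So this form is closed and has the stated class.

Let $(\dot\phi,\dot u,\dot t,\dot p)$ be a tangent vector killed by $dj_\ep$. The components $|z|$, $p$ and $w$ give $\dot t=0$, $\dot p=0$, $\dot u=0$ and $\dot\phi\,u=0$. The components $\arg z$ and $\xi$ give $\dot\phi\,\partial_tH=0$ and $\dot\phi\,d_pH=0$. Tangency to $N$ gives $\dot\phi\,\partial_\phi H=0$. By Lemma \ref{regular}, $u$ and $dH$ do not vanish together, so $\dot\phi=0$. Hence $j_\ep$ is an immersion.

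The image of a point determines $t$, $p$ and $|u|$. If $u\ne0$, then $w$ determines the class of $(\phi,u)$. If $t=0$, then $z=\sqrt\ep\,e^{2i\phi}$ determines $\phi$ modulo $\pi$. In the remaining case $u=0$ and $\sigma\cos2\phi=-1$. Then $2\phi=\pi\pm\theta$, where $\cos\theta=1/\sigma$ and $0\le\theta\le\pi/4$. At these points
\[
\partial_tG=\pi\mp\delta,\qquad \delta:=\tan\theta-\theta+t\kappa'h\sin\theta.
\]
If $\theta>0$ then $0<\delta\le2-\pi/4<\pi$, so $z$ distinguishes the two points. Thus $j_\ep$ is injective. It is an embedding because it is proper as a map to $\{z\ne0\}$.
\end{proof}

For $t\ge T$ the function $G$ is linear in $t$, and so
\begin{equation}\label{cone}
j_0(\phi,e^{s/2}u,e^st,p)=\psi^s\bigl(j_0(\phi,u,t,p)\bigr)\qquad(t\ge T,\ s\ge0).
\end{equation}
By Lemma \ref{regular}, $N_T$ is a regular level. Since $|z|^2=2T$ on $j_0(N_T)$, the projection to $Y$ embeds $j_0(N_T)$ as a Legendrian submanifold. We denote it by $\Lambda$ and identify it with $N_T$.

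The manifold $\Lambda$ is connected. Indeed, it maps with connected fibers onto $\{(\phi,p)\mid 1+h(p)\cos2\phi\ge0\}\subset(\R/\pi\Z)\times P$, and within this set one can always move $\phi$ to $0$.

\subsection{Topology of $N$}

Put $K:=N_{\le2T}$ and $S:=\{\phi=\pi/2,\ p=p_*\}\subset N$.

\begin{lem}\label{plumbing}
\begin{enumerate}
\item[(i):] $S$ is diffeomorphic to $S^k$. The submanifolds $S$ and $\Sigma$ have trivial normal bundles and meet transversely at one point.
\item[(ii):] The inclusion $\Sigma\cup S\to K$ is a homotopy equivalence. For every neighborhood $U$ of $\Sigma\cup S$, there is an embedding $K\to U$ which is the identity on $\Sigma$ and preserves $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Define $t_*\in(1,T)$ by $\kappa(t_*)=1/\sqrt2$. Then $S$ is given by $|u|^2=4t(1-\sqrt2\kappa(t))$. The right hand side is positive exactly on $(0,t_*)$, and has simple zeros at the ends. So $S$ is a sphere, and it is a regular fiber of the projection $(\phi,p):N\to\Sigma$, of which $\Sigma$ is a section. The normal bundle of $\Sigma$ is pulled back from the flat bundle on the circle with monodromy $-1$. It is trivial because $k$ is even. This proves (i).

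The function $t$ has a Morse-Bott minimum along $\Sigma$. At any other critical point, $u$, $H$, $\partial_\phi H$ and $d_pH$ vanish. This forces $\phi=\pi/2$, $\sigma=1$ and $dh=0$, hence $p=p_*$ and $t=t_*$. Near this point the equation of $N$ reads
\[
\sqrt2\,\kappa'(t_*)(t-t_*)=-\frac{|u|^2}{4t_*}+2\Bigl(\phi-\frac\pi2\Bigr)^2+\frac{p_1^2+\cdots+p_m^2}{4}+\text{higher order terms}.
\]
So the critical point is nondegenerate of index $k$.

The sphere $S$ is a component of the fixed set of the involution
\[
(\phi,u,t,p)\mapsto(\pi-\phi,\,u,\,t,\,(p_0,-p_1,\ldots,-p_m)).
\]
For an invariant metric the gradient of $t$ is tangent to $S$, so the descending manifold of the critical point is $S\setminus\Sigma$. Now (ii) follows from Morse theory, the embedding being the negative gradient flow for a large time.
\end{proof}

\section{Proof of Theorem \ref{main} modulo technical results}

\subsection{Two propositions}

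The first one is proved in Section 6.

\begin{prop}\label{loose}
$\Lambda$ is loose in $Y$.
\end{prop}

To state the second one, note that $W=T^*(\R^k\times\R\times P)$, and that $\lambda$ differs from the cotangent Liouville form by an exact form. So every embedding $e:\R^k\times\R\times P\to\R^n$ induces an exact symplectic embedding $W\to\C^n$. Given $e$, we regard $W$ as an open subset of $\C^n$.

Choose a smooth function $\rho:N\to[0,1]$ which is $1$ on $N_{\le1/2}$ and $0$ on $N_{\ge1}$. Define a Lagrangian frame $\Phi_N$ on $N$ by
\[
(\Phi_N)_x:=(dj_\ep)_x\big|_{\ep=\rho(x)}.
\]
Thus $\Phi_N=dj_1$ near $\Sigma$ and $\Phi_N=dj_0$ on $N_{\ge1}$. The next proposition is proved in Section 7.

\begin{prop}\label{formal}
One can choose $e$, an embedding $K\subset L$ and a Lagrangian frame $\Phi$ on $L$ so that
\[
\alpha|_K=[d\phi]/\pi,\qquad \Phi|_K=\Phi_N|_K,\qquad I(\Phi)=0,\qquad \mu(\Phi)=(2-k)\alpha.
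\]
\end{prop}

We fix such choices for the rest of this section.

\subsection{Closing up a cap}

Choose a primitive of the symplectic form on $\C^n$ which equals $\lambda$ on a large compact subset of $W$. With it, $X:=\C^n\setminus P_0$ is a Liouville manifold with a negative end over $Y$. It is simply connected, since $P_0$ has codimension greater than $2$.

Let $C:=L\setminus N_{<T}$. It is connected, because $L$ and $\partial C=\Lambda$ are connected. By (\ref{cone}), the collar $K\cap C$ is identified with $[0,\log2]\times\Lambda$ so that $j_0$ becomes the map
\[
f_\Lambda(s,x):=\psi^s(j_0(x)).
\]
Let $\wh C:=((-\infty,0]\times\Lambda)\cup C$. Extend $\Phi|_C$ by $df_\Lambda$ to a frame $\wh\Phi$ on $\wh C$.

\begin{defn}
A \textit{cap} is an exact, self-transverse Lagrangian immersion $f:\wh C\to X$ such that $f=f_\Lambda$ outside a compact set, and $df$ is homotopic to $\wh\Phi$ through Lagrangian frames by a compactly supported homotopy.
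\end{defn}

A cap is proper and has finitely many double points.

\begin{lem}\label{closing}
For every cap $f$ there is a self-transverse Lagrangian immersion $F:L\to\C^n$ such that:
\begin{enumerate}
\item[(i):] The double points of $F$ are in bijection with those of $f$, and $I(F)=I(f)$.
\item[(ii):] The area class of $F$ is a positive multiple of $\alpha$.
\item[(iii):] $dF$ is homotopic to $\Phi$ through Lagrangian frames.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Step 1.} Choose $s_0>0$ so that $f=f_\Lambda$ on $(-\infty,-s_0]\times\Lambda$ and the homotopy of frames is constant there. The image of the rest of $\wh C$ stays away from $P_0$. So it is disjoint from $\psi^{-s}j_0(N_{\le T})$ for some $s>s_0$, which we fix. Stretching the collar, identify $L$ with
\[
N_{\le T}\cup([-s,0]\times\Lambda)\cup C.
\]
Define $F_0:L\to\C^n$ to be $\psi^{-s}j_0$ on $N_{\le T}$ and $f$ elsewhere.

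By (\ref{cone}), $F_0$ is a smooth Lagrangian immersion on $L\setminus\Sigma$. It is exact there, since it is exact on two pieces with connected intersection $\Lambda$. We have $|z|^2<2Te^{-s}$ on $F_0(N_{<T})$, and $|z|^2\ge2Te^{-s}$ on $f_\Lambda([-s,-s_0]\times\Lambda)$. Hence $F_0(N_{<T})$ is disjoint from the image of $L\setminus N_{<T}$, and the double points of $F_0|_{L\setminus\Sigma}$ are those of $f$.

\textbf{Step 2.} Extend $F_0|_{L\setminus\Sigma}$ to a symplectic immersion of a neighborhood of the zero section in $T^*(L\setminus\Sigma)$. Near $A:=N_{[1/4,1]}$, the maps $\psi^{-s}j_\ep$ converge smoothly to $F_0$ as $\ep\to0$. So for small $\ep>0$ they parametrize the graphs of closed one-forms $\eta_\ep$, through maps $\varphi_\ep$ of the base, where $\eta_\ep\to0$ and $\varphi_\ep\to\mathrm{id}$.

Let $\tilde\alpha$ be a closed form on $L$ representing $\alpha$, and put $c_\ep:=\pi\ep e^{-s}$. The area class of the graph of a closed form $\eta$ is $-[\eta]$. By Lemma \ref{embedding} and the equality $\alpha|_K=[d\phi]/\pi$, near $A$ we can therefore write
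\[
\eta_\ep=-c_\ep\tilde\alpha+d\nu_\ep,
\]
where the functions $\nu_\ep$ converge smoothly to $0$. On $N_{[3/4,1]}$, cut off $\nu_\ep$ to $0$ and $\varphi_\ep$ to the identity. On the rest of $L$ take the graph of $-c_\ep\tilde\alpha$. This gives Lagrangian immersions $F_\ep:L\to\C^n$ which equal $\psi^{-s}j_\ep$ on $N_{\le1/2}$, and which converge to $F_0$ uniformly on $L$ and smoothly on $L\setminus N_{<1/4}$.

\textbf{Step 3.} We check that $F:=F_\ep$ has the required properties for small $\ep>0$. It is injective on $N_{\le1/2}$ by Lemma \ref{embedding}. The images of $N_{\le1/4}$ and $L\setminus N_{<1/2}$ are disjoint, since this holds for $F_0$. On $L\setminus N_{<1/4}$, $F$ is a small perturbation of the self-transverse immersion $F_0$. This proves (i).

On $L\setminus N_{<1/4}$ the area class of $F$ is $c_\ep\alpha$. Restriction to this subset is injective on $H^1$, because $\Sigma$ has codimension $k\ge2$. This proves (ii).

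Finally, $dF$ is $C^0$-close to the frame which is $(d(\psi^{-s}j_{\ep'}))_x$ with $\ep'=\ep\rho(x)$ at points $x\in N_{\le T}$, and $df$ elsewhere. Deform $df$ to $\wh\Phi$, increase $\ep$ to $1$, and then decrease $s$ to $0$ while shortening the collar. The result is $\Phi$, which proves (iii).
\end{proof}

\subsection{End of the proof}

Near $\partial C$, the frame $\Phi$ is the differential of the exact Lagrangian embedding $j_0$. By Theorem \ref{GL}, this embedding extends to an exact Lagrangian immersion $C\to\C^n$ in the relative homotopy class of $\Phi$. Extend it to $\wh C$ by $f_\Lambda$. After a small compactly supported exact perturbation, the immersion is self-transverse and misses $P_0$, since $\dim P_0<n$. Thus we have a cap $f_0$.

Lemma \ref{closing} (i) and (iii) give $I(f_0)=I(\Phi)=0$. By Proposition \ref{loose} we can apply Theorem \ref{caps}, and obtain a cap $f_1$ which is an embedding. Applying Lemma \ref{closing} to $f_1$, we get a Lagrangian embedding $L\to\C^n$. Its Maslov class is $\mu(\Phi)=(2-k)\alpha$, and after a dilation its area class is $\alpha$. \qed

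\section{Proof of Proposition \ref{loose}}

\textbf{Step 1.} Deform $h$ near $p_*$, keeping its values there in $(1,\sqrt2]$, until it equals $\sqrt2$ on an open disk $D\subset P$. The results of Section 4.2 hold throughout the deformation, so $\Lambda$ moves by a Legendrian isotopy. Thus we may assume that $h=\sqrt2$ on $D$.

\textbf{Step 2.} On the subset $\{\mathrm{Re}\,w\ne0,\ p\in D\}$ of $W$ write
\[
w=rv+i(yv+\eta/r),\qquad r>0,\quad v\in S^{k-1},\quad y\in\R,\quad \eta\perp v.
\]
Then $\frac12\mathrm{Im}(\bar w\cdot dw)=\frac12(r\,dy-y\,dr)-\eta\cdot dv$. The slice $\{r=1\}$ meets each Liouville trajectory in this subset once, so it is an open subset of $Y$. On the slice put $z=a+ib$ and $c:=(y+ab)/2$. Then
\[
\lambda=dc-b\,da-\eta\cdot dv-\xi\cdot dp.
\]
So the slice is all of $\R^3\times T^*Q$, where $Q:=S^{k-1}\times D$.

Over $D$ and for $t\ge T$ we have
\[
G=t\beta(\phi),\qquad |u|^2=2t\beta'(\phi),\qquad \beta(\phi):=2\phi+\sqrt2\sin2\phi.
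\]
Taking $|\phi|\le\pi/2$, we have $\beta'>0$ exactly when $|\phi|<\phi_0:=3\pi/8$. By (\ref{model}), $\Lambda$ meets the slice in $\ell\times Q$, where $\ell$ is the curve
\[
a=R\cos\beta,\qquad b=R\sin\beta,\qquad c=\tfrac12(ab-\tan\phi),\qquad R:=\frac1{\sqrt{\beta'}\,\cos\phi},
\]
parametrized by $\phi\in(-\phi_0,\phi_0)$. It is proper, since $R\to\infty$ at both ends.

\textbf{Step 3.} We determine the front of $\ell$, which is its projection to the $(a,c)$-plane. The function $a$ is even, and $b$, $c$ are odd. On $(0,\phi_0)$ the function $\beta$ increases from $0$ to $\pi+\delta_0$, where $\delta_0:=1-\pi/4$. On this interval
\[
a'=R\,(\tau\cos\beta-\beta'\sin\beta),\qquad \tau:=\frac{R'}R=\tan\phi+\frac{2\sqrt2\sin2\phi}{\beta'}>0.
\]
We claim that $a'<0$ there. There are three cases.
\begin{itemize}
\item $\beta<\pi/2$: Here $\phi<\pi/4$, so $\beta'>2$ and $\tan\phi<2\phi$. Hence $\tau<\beta<\beta'\tan\beta$.
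\item $\pi/2\le\beta\le\pi$: Both terms in $a'$ are nonpositive, and they do not vanish together.
\item $\beta>\pi$: Since $\beta(\pi/4)=\pi/2+\sqrt2<\pi$, we have $\phi>\pi/4$. So $\tau>1$ and $\beta'<2$. Also $\tan\beta<\tan\delta_0<1/2$. Hence $\tau>\beta'\tan\beta$, while $\cos\beta<0$.
\end{itemize}
At $\phi=0$ we have $\beta'>4$ and $\tau'<3$. So $a''(0)=R(0)(\tau'(0)-\beta'(0)^2)<0$ and $b'(0)>0$. Therefore the front has a single, ordinary cusp. Its two branches are graphs over the same half-line of the $a$-axis, and they are exchanged by $c\mapsto-c$. They meet exactly where $c=0$.

Now $c(0)=0$ and $c'=ba'$. For $\phi>0$, this derivative is negative while $\beta<\pi$ and positive once $\beta>\pi$. Moreover $c\to+\infty$ as $\phi\to\phi_0$, because $ab=R^2\sin\beta\cos\beta$. So $c$ has exactly one zero in $(0,\phi_0)$. At this zero $b\ne0$, so the slopes $\pm b$ of the two branches differ. By Lemma \ref{fish}, $\Lambda$ is loose. \qed

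\section{Proof of Proposition \ref{formal}}

Let $\pr_1:L\to S^k$ and $\pr_2:L\to S^{n-k}$ be the maps which collapse the summand $M$ and project to the factors. In $\Sigma$ consider the circle $\gamma:=(\R/\pi\Z)\times\{p_*\}$ and the sphere $P_1:=\{0\}\times P$.

\subsection{The embedding of $K$ into $L$}

Since $2\le k\le n-2$, we have $H^1(L;\Z)=H^1(M;\Z)$. As $\alpha$ is primitive, there is an embedded loop in the summand $M$ on which $\alpha$ takes the value $1$. As $M$ is orientable, this loop has a neighborhood $(\R/\pi\Z)\times\R^{n-1}$. Using $P\subset\R^{m+1}\subset\R^{n-1}$ we get a copy of $\Sigma$ in $L$. It has trivial normal bundle, and its sphere $P_1$ lies in a coordinate ball $B$.

In the other summand take spheres $S':=S^k\times\{\mathrm{pt}\}$ and $\{\mathrm{pt}\}\times S^{n-k}$. Join the second one to the copy of $\Sigma$ by a thin tube along an arc which avoids $S'$ and $P_1$. After reflecting one of the two normal framings if necessary, they extend over the tube. So the result $\Sigma'$ has trivial normal bundle, and meets $S'$ transversely at one point. Since $S'$ is a regular fiber of $\pr_2$, the map $\pr_2|_{\Sigma'}$ has degree $\pm1$.

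There is a diffeomorphism $\Sigma\to\Sigma'\cong\Sigma\#S^{n-k}$ which is the identity on $P_1$ and pulls $\alpha$ back to $[d\phi]/\pi$. Since $\Sigma\setminus P_1$ is connected, we may arrange that it takes $\Sigma\cap S$ to $\Sigma'\cap S'$. Choose also a diffeomorphism $S\to S'$ matching these points.

By Lemma \ref{plumbing} (i) and the tubular neighborhood theorem, both $\Sigma\cup S\subset N$ and $\Sigma'\cup S'\subset L$ have neighborhoods modeled on a neighborhood of $\Sigma\vee S$ in $\Sigma\times S$. So the two diffeomorphisms extend to an embedding of a neighborhood of $\Sigma\cup S$ into $L$. Lemma \ref{plumbing} (ii) now gives an embedding $K\subset L$ with $\Sigma=\Sigma'$, $S=S'$ and $\alpha|_K=[d\phi]/\pi$.

\subsection{The choice of $e$}

Let $\zeta:B\to\R^n$ be the coordinate map. Near $P_1$ we have coordinates $(u,\phi,p)$ on $K$. Choose the embedding $e:\R^k\times\R\times P\to\R^n$ so that
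\[
e(u,1+\phi,p)=\zeta(u,\phi,p)\qquad\text{for small }(u,\phi).
\]

\begin{lem}\label{skeleton}
The restriction of $\Phi_N$ to $P_1$ is homotopic to that of any Lagrangian frame on $L$. The Maslov class of $\Phi_N$ takes the value $2-k$ on $\gamma$.
\end{lem}
\begin{proof}
Near $\Sigma$ we have $\Phi_N=dj_1$, $G=2t\phi$ and $t=|u|^2/4$. So $j_1(P_1)=\{w=0,\,z=1,\,\xi=0\}$ lies in the zero section of $W$, and along $P_1$
\[
dj_1(\dot u,\dot\phi,\dot p)=(\dot u,\,2i\dot\phi,\,\dot p).
\]
Move the coefficient $2i$ to $1$ within $\C\setminus\{0\}$. The resulting frame is tangent to the zero section, and the embedding $W\to\C^n$ takes it to $d\zeta$. All frames on the ball $B$ are homotopic, so the first assertion follows.

The loop $j_1(\gamma)$ lies in the contractible set $\{0\}\times\C\times\{(p_*,0)\}$, so we can compute its Maslov index in the product trivialization of $TW$. The tangent planes along it are
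\[
e^{-i\phi}\R^k\oplus ie^{2i\phi}\R\oplus T_{p_*}P\qquad(0\le\phi\le\pi).
\]
Thus $\det^2$ is a constant times $e^{2i(2-k)\phi}$, and has degree $2-k$.
\end{proof}

\subsection{The choice of $\Phi$}

By assumption (iii) of Theorem \ref{main}, there is a frame $\Phi$ on $L$ with $I(\Phi)=0$. We modify it three times, by maps to $U(n)$ which factor through $S^1$, $S^k$ and $S^{n-k}$. By Lemma \ref{index} the index remains zero. The last two modifications do not change the Maslov class, since those spheres are simply connected.

\textbf{Step 1.} Since $L$ is orientable, $\mu(\Phi)$ is divisible by $2$, and so is $(2-k)\alpha$. Multiplying $\Phi$ by a suitable map $L\to U(1)\subset U(n)$, we achieve $\mu(\Phi)=(2-k)\alpha$.

\textbf{Step 2.} Let $g:K\to U(n)$ be such that $\Phi_N|_K$ is homotopic to $g\Phi|_K$. We update $g$ whenever we change $\Phi$. Since $\pr_1|_S$ is a diffeomorphism, $g|_S=g_1\circ\pr_1|_S$ for some $g_1:S^k\to U(n)$. Replace $\Phi$ by $(g_1\circ\pr_1)\Phi$. Then $g|_S$ is null-homotopic.

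\textbf{Step 3.} By Lemma \ref{skeleton}, $g$ is null-homotopic on $P_1$. It is also null-homotopic on $\gamma$, because the Maslov indices of $\Phi_N$ and $\Phi$ agree there. So, up to homotopy, $g|_\Sigma$ factors through the collapse
\[
\Sigma\to\Sigma/(\gamma\vee P_1)=S^{n-k}.
\]
By Hopf's theorem, this collapse is homotopic to $\pr_2|_\Sigma$ up to a reflection. Hence $g|_\Sigma$ is homotopic to $g_2\circ\pr_2|_\Sigma$ for some $g_2:S^{n-k}\to U(n)$. Replace $\Phi$ by $(g_2\circ\pr_2)\Phi$. Then $g|_\Sigma$ is null-homotopic, and $g|_S$ remains so because $\pr_2$ is constant on $S$.

Now $g$ is null-homotopic on the wedge $\Sigma\cup S$, hence on $K$ by Lemma \ref{plumbing} (ii). So $\Phi|_K$ is homotopic to $\Phi_N|_K$. Extending this homotopy over $L$, we achieve $\Phi|_K=\Phi_N|_K$. \qed

\begin{thebibliography}{99}

\bibitem{Audin} M. Audin, \textit{Fibr\'es normaux d'immersions en dimension double, points doubles d'immersions lagrangiennes et plongements totalement r\'eels}, Comment. Math. Helv. 63 (1988), 593--623.

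\bibitem{ALP} M. Audin, F. Lalonde, L. Polterovich, \textit{Symplectic rigidity: Lagrangian submanifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994.

\bibitem{CE} K. Cieliebak, Y. Eliashberg, \textit{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{DG} G. Dimitroglou Rizell, R. Golovko, \textit{Legendrian submanifolds from Bohr-Sommerfeld covers of monotone Lagrangian tori}, arXiv:1901.08415.

\bibitem{EEMS} T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, \textit{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013), 1772--1803.

\bibitem{EMi} Y. Eliashberg, N. Mishachev, \textit{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{EM} Y. Eliashberg, E. Murphy, \textit{Lagrangian caps}, Geom. Funct. Anal. 23 (2013), 1483--1514; arXiv:1303.0586.

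\bibitem{Fukaya} K. Fukaya, \textit{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in: Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006, 231--276.

\bibitem{Gromov} M. Gromov, \textit{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{HL} R. Harvey, H. B. Lawson, \textit{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem{Irie} K. Irie, \textit{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. 13 (2020), 870--938; arXiv:1801.04633.

\bibitem{Lees} J. A. Lees, \textit{On the classification of Lagrange immersions}, Duke Math. J. 43 (1976), 217--224.

\bibitem{Li1} S. Li, \textit{The topology of Lagrangian submanifolds via open-closed string topology}, arXiv:2604.08481.

\bibitem{Li2} S. Li, \textit{Floer theory on based loops and fundamental groups of Lagrangians in $\C^n$}, arXiv:2611.06574.

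\bibitem{Murphy} E. Murphy, \textit{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem{Polterovich} L. Polterovich, \textit{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. 1 (1991), 198--210.

\bibitem{Whitney} H. Whitney, \textit{The self-intersections of a smooth $n$-manifold in $2n$-space}, Ann. of Math. 45 (1944), 220--246.

\bibitem{Yoshiyasu} T. Yoshiyasu, \textit{On Lagrangian embeddings of closed nonorientable 3-manifolds}, Algebr. Geom. Topol. 19 (2019), 1619--1630.

\end{thebibliography}

\end{document}
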